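\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{An exponential bound for the number of rational maps\\
between varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an $n$-dimensional complex variety $X$ of general type has at
most $\exp(c_n\vol(X))$ dominant rational maps to varieties of general type,
all targets being counted together. Nothing is assumed about the canonical
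maps or the minimal models. We expand pluricanonical forms along a
transcendental arc and show that a number of terms linear in the volume
is enough to distinguish the maps. A weighted B\'ezout inequality then gives
the bound.
\end{abstract}

\section{Introduction}

By a theorem of de Franchis \cite{dF}, there are only finitely many
non-constant morphisms between two curves of genus at least $2$. Kobayashi and
Ochiai \cite{KO} extended this to every dimension: if $Z$ is of general type,
the set
$$
M(X,Z)=\{f:X\dashrightarrow Z\,|\,f\text{ dominant}\}
$$
has a finite number $m(X,Z)$ of elements. One can also let the target vary.
By the work of Maehara \cite{Ma} and the boundedness of pluricanonical maps
(\cite{HM}, \cite{Tk1}, \cite{Ts}), the sum
$$
m(X)=\sum_Z m(X,Z)
$$
is finite, where $Z$ runs over the birational classes of varieties of general
type of positive dimension. Our aim is to estimate these numbers in terms of
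the canonical volume $v=\vol(X)$, which equals $K_X^n$ when $K_X$ is nef.

For a curve of genus $g$, Tanabe obtained bounds of the form $(cg)^{2g}$, in
\cite{Ta1} for a fixed target and recently in \cite{Ta2} for a variable one.
For $n$-dimensional manifolds with ample canonical bundles, Bandman and Dethloff
\cite{BD} proved that $m(X,Z)\le (av)^{bv^2}$, where $a,b$ depend on $n$.
Heier \cite{He} allowed the canonically polarized target to vary and found the
bound $(av)^{bv^{n+5}}$ by using Chow varieties. This approach was pursued for
targets of general type by Guerra and Pirola \cite{GP}.

The work closest to ours is that of Naranjo and Pirola \cite{NP}, who
represent a map by vectors in the transcendental lattice. Put
$\rho=K_X^n/K_Z^n$. Besides sharpening \cite{Ta1}, they show that for minimal
surfaces with $p_g(Z)\ge2$
$$
m(X,Z)\le 4(K_X^2)^2\left[(4\sqrt2\rho+1)^{2b_2(X)-2}-(4\sqrt2\rho-1)^{2b_2(X)-2}\right].
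$$
For a given $Z$, the logarithm of this bound has order $v\log v$. They have
a related result for threefolds. In dimension $n$ they prove
$$
m(X,Z)\le 2n(K_X^n)^2(2\rho+1)^{b_n(X)b_n(Z)},
$$
provided that $X$ and $Z$ are smooth with nef canonical bundles and that the
canonical image of $Z$ has dimension at least $n-1$.

Here we remove all these hypotheses, let the target vary, and obtain an
exponent which is linear in the volume:
$$
m(X)\le\exp(c_n\vol(X)).
$$

The proof uses no lattices. Suppose first that $Z$ is fixed, and that $n+2$
pluricanonical forms map it birationally onto a hypersurface $F=0$ of degree
$\delta$. A dominant map gives a solution of $F(t)=0$, where $t$ is a tuple of
pluricanonical forms on $X$. There are $O(v)$ unknowns, so B\'ezout's theorem
gives $\delta^{O(v)}$. Since $\delta$ may be as large as $v$, this is not enough.

We therefore expand $t$ along an arc and give the coefficient of order $j$ a
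weight proportional to $j$. In the weighted B\'ezout number the powers of
$\delta$ almost cancel, and the result is $\exp(O(v))$ as long as only $O(v)$
terms of the expansion are used. The geometric part of the proof shows that
so few terms suffice.

For a variable target there is no equation $F$. We use instead a second,
unknown, arc which has the same image as the first one. The geometric part is
now harder. It rests on Castelnuovo theory and on a lower bound for a
plurigenus in terms of the volume.

Counting rigid maps by the components of a parameter space is the strategy
of \cite{Ma}, \cite{He} and \cite{GP}. Binyamini \cite{Bi} used refined
B\'ezout estimates in jet spaces to get singly exponential bounds in
differential algebra. Our use of a determinant to limit an order of contact is
in the spirit of Osgood \cite{Os}, and the reduction to maps which do not
factor was used for curves in \cite{AP}.

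We now state the results in the order in which they are proved. The
preliminaries are collected in \S2. In \S3 we treat a fixed target. We write
$P_j(X)=h^0(X,jK_X)$.

\begin{theorem}\label{thfixed}
Let $X,Z$ be $n$-dimensional varieties of general type with
$M(X,Z)\ne\emptyset$. Assume that $|mK_Z|$ maps $Z$ birationally onto a
variety of degree $\delta$. Put $u=P_m(X)$ and $k=P_{(n+2)m+1}(X)$. Then
$$
m(X,Z)\le\left(\delta\,\frac{(u+k)^u}{(u-1)!}\right)^{n+2}.
$$
In particular $m(X,Z)\le\exp(c_n\vol(X))$, where $c_n$ depends only on $n$.
\end{theorem}

\begin{corollary}\label{corsurf}
Let $X,Z$ be surfaces of general type, with $X$ minimal. Put
$u=10K_X^2+\chi(\mathcal O_X)$. Then $m(X,Z)\le 81\,u^8\,60^{4u}$.
\end{corollary}

In \S4 we count the generically finite maps up to birational equivalence of
their targets, that is, we count subfields.

\begin{theorem}\label{thsub}
Let $X$ be an $n$-dimensional variety of general type. Then $\C(X)$ has at
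most $\exp(c_n\vol(X))$ subfields of finite index which are function fields
of varieties of general type.
\end{theorem}

In \S5 we include the targets of lower dimension and obtain the main result.

\begin{theorem}\label{thmain}
For every $n\ge1$ there is a constant $c_n$ with the following properties.
\begin{enumerate}
\item[a)] If $X$ is an $n$-dimensional variety of general type, then
$$m(X)\le\exp(c_n\vol(X)).$$
\item[b)] If $X$ is any smooth projective $n$-dimensional variety and $|D|$
defines a generically finite rational map on $X$, then
$$m(X)\le\exp(c_n\vol(K_X+3nD)).$$
\end{enumerate}
\end{theorem}

The constants can be computed from $n$ and the integer $r$ of Theorem
\ref{known} a). They are large, and the estimates of \cite{NP} may be
smaller for particular pairs, for instance when $\rho$ is small.

We do not determine the true order of growth. Heier's conjecture \cite{He}
that $m(X,Z)$ is polynomially bounded for curves is not settled here. For $m(X)$
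no polynomial bound is possible, in any dimension (Remark \ref{lower}).

\section{Notations and Preliminaries}

\subsection{Notations}

The ground field is $\C$. The letters $X,Z$ denote smooth irreducible
projective varieties, $n=\dim X$, and $\K=\C(X)$. A subfield
$\C\subsetneq L\subset\K$ is \emph{of general type} if its smooth projective
models are. Plurigenera are always those of a smooth model. The volume of a
divisor is $\vol(D)=\limsup n!\,h^0(jD)/j^n$, and $\vol(X)=\vol(K_X)$.

We rely on the following results.

\begin{theorem}\label{known}\
\begin{enumerate}
\item[a)] {\rm(\cite{HM}, \cite{Tk1}, \cite{Ts})} There is an integer
$r=r(n)$ such that $|jK_X|$ is birational for all $j\ge r$ and all
$n$-dimensional $X$ of general type.
\item[b)] {\rm(\cite{KO})} If $Z$ is of general type, $M(X,Z)$ is finite.
\item[c)] {\rm(\cite{Ma}, \cite{HM}; see also \cite{GP})} The field $\K$ has
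finitely many subfields of general type.
\item[d)] {\rm(\cite{Tk2})} Let $\mathcal Y\to T$ be a projective surjective
morphism with connected fibres from a smooth variety to a smooth curve, and
let $E$ be an irreducible component of a fibre. Then, for every $j\ge1$,
$P_j(E)\le P_j(\mathcal Y_b)$ for general $b\in T$.
\end{enumerate}
\end{theorem}

Recall that $\vol(X)\ge\deg(f)\vol(Z)$ for a dominant generically finite map
$f:X\dashrightarrow Z$. If $|jK_X|$ is birational, its image has degree at most
$j^n\vol(X)$. Hence
\begin{equation}\label{minvol}
\vol(X)\ge r^{-n}
\end{equation}
for $X$ of general type. The symbol $c_n$ stands for a positive constant which
depends only on $n$ and may change from line to line. By \eqref{minvol},
constants and powers of $\vol(X)$ can be absorbed in $\exp(c_n\vol(X))$.

\subsection{Sections and volumes}

\begin{lemma}\label{volumes}
Let $D,M$ be divisors on $X$ such that $|M|$ defines a generically finite
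rational map.
\begin{enumerate}
\item[a)] $h^0(D)\le\vol(D+nM)/n!$.
\item[b)] If $D$ is big and $M$ is nef, then $h^0(K_X+D+nM)\ge\vol(D)/n^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) We may assume $h^0(D)>0$, so that $D+nM$ is big. Take a general point $x$ and
sections $t_0,\dots,t_n$ of $M$ such that $t_0(x)\ne0$ and the $t_i/t_0$,
$i\ge 1$, are local coordinates centred at $x$. Attach to a non-zero section the
lexicographically smallest exponent in its Taylor series. This valuation takes
exactly $h^0(D)$ values on $H^0(D)$, and it takes every value in $\{0,1\}^n$
on $H^0(nM)$. So the Okounkov body of $D+nM$, being convex, contains $h^0(D)$
unit cubes with disjoint interiors. Its Euclidean volume is $\vol(D+nM)/n!$ by
\cite[Theorem A]{LM}.

b) Put $h=h^0(K_X+D+nM)$, and choose $h$ distinct points such that no non-zero
section vanishes at all of them. Let $\pi:X'\to X$ be their blow-up and $E$
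the sum of the divisors over them. Suppose that $hn^n<\vol(D)$. Vanishing to
order $jn$ at the points imposes at most $hn^nj^n/n!+O(j^{n-1})$ conditions,
so $D'=\pi^*D-nE$ is big. By Nadel vanishing for the asymptotic multiplier
ideal \cite[11.2.12]{La}, the sheaves
$$
\mathcal O_{X'}(K_{X'}+D'+j\pi^*M)\otimes\mathcal J(\|D'\|),\qquad j\ge0,
$$
have no higher cohomology. Their Euler characteristic is a polynomial of
degree $n$ in $j$, so one of those with $0\le j\le n$ has a non-zero section.
As $h^0(M)>0$, the divisor
$$
K_{X'}+D'+n\pi^*M=\pi^*(K_X+D+nM)-E
$$
has a non-zero section too. This contradicts the choice of the points.
\end{proof}

Taking $M=rK_X$ in a), we get for $X$ of general type
\begin{equation}\label{pluri}
P_j(X)\le(j+nr)^n\vol(X).
\end{equation}

\subsection{Jacobian determinants}\label{jac}

Let $x_1,\dots,x_n$ be a transcendence basis of $\K$. Put
$\partial_i=\partial/\partial x_i$ and $\omega=dx_1\wedge\dots\wedge dx_n$. Fix
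$m\ge1$ and a non-zero rational $m$-canonical form $s_*$, and put
$l=(n+2)m+1$. We consider the subspaces of $\K$
$$
U=\frac1{s_*}H^0(X,mK_X),\qquad
W_j=\frac1{(s_*^{n+2}\omega)^j}H^0(X,jlK_X).
$$
A non-zero column $t=(t_0,\dots,t_{n+1})\in\K^{n+2}$ defines a map
$\varphi_t:X\dashrightarrow\PP^{n+1}$. We denote by $L(t)\subset\K$ the field
generated by the ratios of its entries. Define the row $J(t)$ by
$$
J(t)\cdot t'=\det(t,\partial_1t,\dots,\partial_nt,t').
$$
Then $\varphi_t$ is generically finite if and only if $J(t)\ne0$, and
\begin{equation}\label{kill}
J(t)\cdot t=J(t)\cdot\partial_it=0.
\end{equation}

One has $J(ht)=h^{n+1}J(t)$ for $h\in\K$. Together with the chain rule, this
shows that the $((n+1)m+1)$-canonical forms $J_a(t)s_*^{n+1}\omega$ depend only
on the forms $t_0s_*,\dots,t_{n+1}s_*$, and not on $s_*$ or on the $x_i$. So the
construction commutes with generically finite pull-back and takes regular forms
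to regular forms. In particular
\begin{equation}\label{inW}
J(t)\cdot t'\in W_1\qquad\text{for all }t,t'\in U^{n+2}.
\end{equation}

\subsection{Adapted arcs}

An \emph{arc} of a function field is a $\C$-embedding of it in $\C((\tau))$. It
is \emph{adapted} to a finite-dimensional subspace $W$ if the orders of the
non-zero elements of $W$ are $0,1,\dots,\dim W-1$. In that case an element of
$W$ which vanishes modulo $\tau^{\dim W}$ is zero. An arc is adapted to a
non-zero element if it is adapted to its span, that is, if the element
becomes a unit of $\C[[\tau]]$.

\begin{lemma}\label{arc}
There is an arc of $\K$ adapted to any given finite collection of
finite-dimensional subspaces.
\end{lemma}

\begin{proof}
Take a point $p\in X$ where the $x_i$ are regular, non-zero and have
independent differentials. Let $\alpha_1,\dots,\alpha_n\in\C$ be linearly
independent over $\mathbb Q$. The equations $x_i=x_i(p)e^{\alpha_i\tau}$
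define a small disc in $X$. It is Zariski dense, because the functions
$e^{\alpha_i\tau}$ are algebraically independent. So $\K$ embeds in the field of
meromorphic functions on the disc. Choose a basis of each subspace, and move
the origin to a point where these bases are holomorphic and their Wronskians
do not vanish.
\end{proof}

\subsection{Counting lemma}

We need the classical weighted B\'ezout inequality in a form which counts the
components of all dimensions.

\begin{lemma}\label{bezout}
Give the coordinates of $\C^N$ positive integer weights $w_1,\dots,w_N\le D$.
If $\Sigma\subset\C^N$ is defined by polynomials of weighted degree at most $D$,
then it has at most $D^N/(w_1\cdots w_N)$ irreducible components.
\end{lemma}

\begin{proof}
For a closed set $Y\subset\C^N$ put $\|Y\|=\sum\deg(Y')D^{\dim Y'}$, summing
over its irreducible components. By B\'ezout's theorem, imposing an equation of
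ordinary degree at most $D$ does not increase $\|Y\|$.

For each component $\Gamma$ of $\Sigma$ choose an affine subspace
$\Lambda_\Gamma$ meeting it in a finite non-empty set, and a point $p_\Gamma$ of
this set. Choose $b\in\C^N$ which differs from every $p_\Gamma$ in every
coordinate, and put $\pi(z)=(b_i+z_i^{w_i})_i$. The sets $\pi^{-1}\Sigma$ and
$\pi^{-1}\Lambda_\Gamma$ have equations of ordinary degree at most $D$. Hence
$$
\|\pi^{-1}\Sigma\|\le D^N,\qquad
\|\pi^{-1}\Gamma\|\ge\|\pi^{-1}(\Gamma\cap\Lambda_\Gamma)\|\ge w_1\cdots w_N.
$$
As $\pi$ is finite and flat, each component of $\pi^{-1}\Gamma$ maps onto
$\Gamma$. Therefore $\|\pi^{-1}\Sigma\|=\sum_\Gamma\|\pi^{-1}\Gamma\|$.
\end{proof}

\begin{corollary}\label{series}
Let $S=\C[\tau]/(\tau^k)$. Let $\Sigma\subset\C^w\times S^q$ be defined by
polynomials with coefficients in $S$, of degree at most $b$ in the first $w$
variables and at most $E\ge1$ in the last $q$. Then $\Sigma$ has at most
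$(b+1)^{w+qk}(Ek\,e^k)^q$ irreducible components.
\end{corollary}

\begin{proof}
Give weight $Ek$ to the coordinates of $\C^w$. In each copy of $S$, give weight
$1$ to the constant term and weight $Ej$ to the coefficient of $\tau^j$,
$j\ge1$. For $j<k$, the coefficient of $\tau^j$ in an equation has weighted
degree at most $bEk+E+Ej\le(b+1)Ek$. Lemma \ref{bezout} gives the bound
$(b+1)^{w+qk}(Ek^k/(k-1)!)^q$, and $k^k/k!\le e^k$.
\end{proof}

\section{Fixed target}

Let $X,Z,m,\delta,u,k$ be as in Theorem \ref{thfixed}. In the notation of
\ref{jac}, $u=\dim U$ and $k=\dim W_1$.

\subsection{The geometric lemma}

Since $Z$ is not rational, $u\ge P_m(Z)\ge n+2$. General sections
$s_0,\dots,s_{n+1}$ of $mK_Z$ map $Z$ birationally onto a hypersurface
$Y\subset\PP^{n+1}$, with an irreducible equation $F$ of degree $\delta$. We
write $F_a$ for its partial derivatives. To $f\in M(X,Z)$ we attach
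$$
t_f=(f^*s_0/s_*,\dots,f^*s_{n+1}/s_*)\in U^{n+2}.
$$
Then $F(t_f)=0$, $J(t_f)\ne0$, and some $F_a(t_f)$ is non-zero. Different maps
give tuples which are not proportional over $\K$.

Fix an arc adapted to $U$, to $W_1$, to the spaces $\partial_iU$, and to the
finitely many non-zero elements $F_a(t_f)$. Define
$$
\Sigma=\{t\in U^{n+2}\,|\,F(t)\equiv\partial_1(F(t))\equiv\dots\equiv
\partial_n(F(t))\equiv0\bmod\tau^k\}.
$$
This closed set contains all the $t_f$.

\begin{lemma}\label{geom1}
Let $\Gamma$ be an irreducible component of $\Sigma$ containing $t_f$. Then
every element of $\Gamma$ is proportional to $t_f$ over $\K$.
\end{lemma}

\begin{proof}
Let $t$ be a general point of $\Gamma$, and let $\dot t\in U^{n+2}$ be tangent to
$\Gamma$ at $t$. Then $J(t)\ne0$ and some $F_a(t)$ is a unit of $\C[[\tau]]$,
because these open conditions hold at $t_f$. Euler's identity, the equations of
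$\Sigma$, and the derivative of the first equation along $\dot t$ give
$$
\sum_aF_a(t)\,t_a\equiv\sum_aF_a(t)\,\partial_it_a\equiv
\sum_aF_a(t)\,\dot t_a\equiv0\mod\tau^k.
$$
By Cramer's rule, $J(t)\cdot\dot t\equiv0$ modulo $\tau^k$. This element lies in
$W_1$ by \eqref{inW}, and $\dim W_1=k$. Therefore $J(t)\cdot\dot t=0$.

Consider the rational map
$$
\Phi:X\times\Gamma\dashrightarrow\PP^{n+1},\qquad(x,t)\longmapsto\varphi_t(x).
$$
At a general point, the vectors $t(x)$, $\partial_it(x)$ and all the
$\dot t(x)$ lie in the hyperplane of $\C^{n+2}$ defined by $J(t)(x)$. So
$d\Phi$ has rank at most $n$. The closure of the image of $\Phi$ is irreducible
and contains $Y$, hence it equals $Y$.

Thus a general $t\in\Gamma$ defines a dominant map to $Y$, and is proportional to
$t_g$ for some $g\in M(X,Z)$. Being proportional to $t_g$ is a closed condition,
and $M(X,Z)$ is finite. So one $g$ works for all of $\Gamma$, and $g=f$ because
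$t_f\in\Gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{thfixed}}

By Lemma \ref{geom1}, it is enough to count the components of $\Sigma$. Take a
basis $b_0,\dots,b_{u-1}$ of $U$ with $\ord_\tau b_j=j$, and write
$t_a=\sum_jc_{aj}b_j$. Give $c_{a0}$ the weight $1$, and $c_{aj}$ the weight
$\delta j$ for $j\ge1$.

The coefficient of $\tau^j$ in $t_a$ involves only the $c_{ai}$ with $i\le j$,
so it has weighted degree at most $1+\delta j$. Hence, for $j<k$, the
coefficients of $\tau^j$ in $F(t)$ and in $F_a(t)$ have weighted degree at most
$\delta+\delta j\le\delta k$. The coefficients of $\partial_it_a$ are linear
forms, of weighted degree at most $\delta u$. So all the equations of $\Sigma$
have weighted degree at most $\delta(u+k)$, and Lemma \ref{bezout} gives
$$
m(X,Z)\le\left(\frac{\delta^u(u+k)^u}{\delta^{u-1}(u-1)!}\right)^{n+2}
=\left(\delta\,\frac{(u+k)^u}{(u-1)!}\right)^{n+2}.
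$$

This is at most $(\delta(u+k)e^{u+k})^{n+2}$. For $m=r$ we have
$\delta\le r^n\vol(Z)\le r^n\vol(X)$, and $u+k\le c_n\vol(X)$ by \eqref{pluri}.
The last assertion of the theorem follows. \qed

\begin{proof}[Proof of Corollary \ref{corsurf}]
By \cite{Bo} we may take $m=5$. Since
$P_j(X)=\binom j2K_X^2+\chi(\mathcal O_X)$ for $j\ge2$, and
$\chi(\mathcal O_X)\ge1$, we have $k=P_{21}(X)\le21u$ and
$\delta\le25K_X^2\le3u$. The bound is then at most $(3u^2(22e)^u)^4$, and
$22e<60$.
\end{proof}

\section{Variable target}

In this section $X$ is of general type, and
$$
m=nr+3,\qquad l=(n+2)m+1,\qquad\kappa=(2ln)^n.
$$

\subsection{Forms coming from a subfield}

Let $L\subset\K$ be a subfield of general type and of finite index. Denote by
$A_j(L)\subset H^0(X,jK_X)$ the space of regular forms which are pull-backs of
\emph{rational} $j$-canonical forms of $L$. These spaces are described by
Campana's orbifold base (\cite{Ca}; see also \cite[\S2]{BJR}). We recall the
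description in the course of the next proof.

\begin{lemma}\label{growth}
For all $j\ge1$ one has $\dim A_{jl}(L)\le\kappa j^n\dim A_m(L)$.
\end{lemma}

\begin{proof}
Let $f:X\dashrightarrow Z$ correspond to $L$. Only finitely many prime divisors
of $X$ are contracted by $f$, and each induces a divisorial valuation of $L$.
After blowing up $Z$ we may assume that none is contracted. We may also assume
that the moving part $M\le rK_Z$ of $|rK_Z|$ is base point free.

For a prime divisor $G\subset Z$, let $e_G$ be the least ramification index of
the valuations of $\K$ over $G$, and put $\Delta=\sum_G(1-1/e_G)G$. If such a
valuation has ramification index $e'$, the pull-back of a rational $j$-canonical
form $\alpha$ has order $e'\ord_G\alpha+j(e'-1)$ along it. These valuations are
divisorial, and they include all the prime divisors of $X$. So $f^*\alpha$ is
regular if and only if all these orders are non-negative. In other words,
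$$
A_j(L)\cong H^0(Z,\lfloor j(K_Z+\Delta)\rfloor).
$$

Put $v_L=\vol(K_Z+\Delta)$. Lemma \ref{volumes} a) gives
$$
\dim A_{jl}(L)\le(jl+nr)^nv_L\le(2l)^nj^nv_L.
$$
The divisor $B=2K_Z+\lceil\Delta\rceil$ has volume at least $v_L$, since $K_Z$
is big. The non-zero coefficients of $\Delta$ are at least $1/2$, so
$K_Z+B+nM\le\lfloor m(K_Z+\Delta)\rfloor$. By Lemma \ref{volumes} b),
$\dim A_m(L)\ge v_L/n^n$.
\end{proof}

\subsection{Linear systems of slow growth}

For $V\subset H^0(X,lK_X)$, let $V^j\subset H^0(X,jlK_X)$ be the span of the
products of $j$ elements of $V$. If $V$ is birational, every rational function is
a quotient of two elements of some $V^j$. We need a uniform value of $j$ for
quotients of $l$-canonical forms.

\begin{lemma}\label{castel}
There is an integer $j_0$, depending only on $n$, with the following property.
Assume that $V\subset H^0(X,lK_X)$ defines a birational map and that
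$$
\dim V^j\le\kappa j^n\dim V\qquad\text{for }1\le j\le j_0.
$$
Then for all non-zero $s,s'\in H^0(X,lK_X)$ there are non-zero $A,B\in V^{j_0}$
with $sA=s'B$.
\end{lemma}

\begin{proof}
Put $j_1=2^nn!(n+2)\kappa$ and $\beta=2lj_1$. Choose $j_0\ge2j_1$ such that
\begin{equation}\label{j0}
2(j_0-j_1)^n>(j_0+n+\beta)^n.
\end{equation}
Let $Y$ be the image of $X$, $d$ its degree and $c$ its codimension. As $X$ is not
rational, $c\ge1$, and so $\dim V=c+n+1\le(n+2)c$.

A general zero-dimensional linear section of $Y$ consists of $d$ points in
linearly general position in $\PP^c$. They impose at least $\min(d,jc+1)$
conditions on forms of degree $j$ (see \cite[Ch.~III]{ACGH}). The first difference
of the Hilbert function of a variety is at least the Hilbert function of a general
hyperplane section. Using this $n$ times we find
\begin{equation}\label{hilb}
\dim V^{j+i}\ge\binom{i+n}n\min(d,jc+1).
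\end{equation}
For $i=j=j_1$, the hypothesis and \eqref{hilb} give $\min(d,j_1c+1)\le j_1c$.
Hence $d\le j_1c$. Applying \eqref{hilb} again,
\begin{equation}\label{below}
\dim V^{j_0}\ge d\,(j_0-j_1)^n/n!.
\end{equation}

By Castelnuovo's bound, the geometric genus of a general curve section of $Y$
satisfies
$$
g\le\sum_{j\ge1}\max(0,d-jc-1)\le j_1d.
$$
Blow up $X$ so that the moving parts $M$ of $V$ and $H$ of $|lK_X|$ are base
point free. Then $M^n=d$, and adjunction gives
$K_X\cdot M^{n-1}\le2g-2\le2j_1d$. Thus $H\cdot M^{n-1}\le\beta d$. The sequence
$H^i\cdot M^{n-i}$ is log-concave by the Khovanskii--Teissier inequalities
\cite[\S1.6]{La}, so $H^i\cdot M^{n-i}\le\beta^id$ for all $i$. Now Lemma
\ref{volumes} a) gives
$$
h^0(j_0M+H)\le((j_0+n)M+H)^n/n!\le d\,(j_0+n+\beta)^n/n!.
$$
After removal of the fixed parts, $sV^{j_0}$ and $s'V^{j_0}$ are subspaces of
$H^0(j_0M+H)$. By \eqref{j0} and \eqref{below} their intersection is non-zero.
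\end{proof}

\subsection{Pairs of arcs}

Let $\delta\le m^n\vol(X)$ now be the degree of the $m$-canonical image of $X$.
Take general sections $s_0,\dots,s_{n+1}$ of $mK_X$, and put $x_i=s_i/s_0$ for
$1\le i\le n$ and $y=s_{n+1}/s_0$. We use the notation of \ref{jac} with these
$x_i$ and with $s_*=s_0$. We have $\K=\C(x,y)$, and the minimal polynomial
$F(x,Y)$ of $y$ has degree $\delta$, both in $Y$ and in $(x,Y)$. Put
$$
z=1/F_Y(x,y),\qquad R=\C[x,y,z]\subset\K.
$$
The algebra $R$ is defined by the relations $F=0$ and $zF_Y=1$, and it is
\'etale over $\C[x]$.

\begin{lemma}\label{degrees}
The elements of $U$ and of $\partial_iU$ can be written as polynomials of degree at
most $3\delta$ in $x,y,z$.
\end{lemma}

\begin{proof}
Let $g\in U$, and let $F_\varepsilon(x,Y)$ be the characteristic polynomial of
$y+\varepsilon g$ over $\C(x)$. The homogeneous coordinate ring of the
$m$-canonical image is finite over $\C[s_0,\dots,s_n]$. So $F_\varepsilon$ is a
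polynomial in $\varepsilon,x,Y$, of degree at most $\delta$ in $(x,Y)$.
Differentiating $F_\varepsilon(x,y+\varepsilon g)=0$ at $\varepsilon=0$, we get
$g=zP(x,y)$ with $\deg P\le\delta$. Finally, $\partial_iy=-zF_{x_i}$ and
$\partial_iz=-z^2(F_{Yx_i}-zF_{x_i}F_{YY})$ have degree at most $2\delta$.
\end{proof}

Put $k=P_{j_0l}(X)$ and $S=\C[\tau]/(\tau^k)$, so that $\dim W_j\le k$ for
$j\le j_0$. Choose a non-zero $h\in R$ with $W_j\subset R[1/h]$ for $j\le j_0$.

We call $L\subsetneq\K$ \emph{maximal} if it has finite index, is of general type,
and no field lies strictly between $L$ and $\K$. There are finitely many such
fields, by Theorem \ref{known} c). For each of them we make the following choices.
\begin{itemize}
\item An $L$-embedding $\sigma_L:\K\to\overline\K$ other than the inclusion. By
maximality, its field of fixed elements is exactly $L$.
\item An element $\theta_L\in\{x_1,\dots,x_n,y\}$ with
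$\sigma_L(\theta_L)\ne\theta_L$.
\item Non-zero elements $g_1\in s_0^{-1}A_m(L)$ and
$g_2\in(s_0^{n+1}\omega)^{-1}A_{(n+1)m+1}(L)$. We put
$\lambda_L=g_1/\sigma_L(g_1)$ and $\mu_L=g_2/\sigma_L(g_2)$. These quotients do not
depend on $g_1,g_2$.
\end{itemize}
For $g\in W_j$ put
$$
T_{L,j}(g)=g-(\lambda_L\mu_L)^j\sigma_L(g).
$$
This vanishes if and only if $g/(g_1g_2)^j\in L$. Hence
$\ker T_{L,j}\cong A_{jl}(L)$.

Let $\K'$ be a finite extension of $\K$ containing all the fields $\sigma_L(\K)$.
By Lemma \ref{arc} we can fix an arc of $\K'$ which is adapted, for all maximal $L$
and all $j\le j_0$, to
\begin{itemize}
\item the spaces $W_j$ and $T_{L,j}(W_j)$;
\item the elements $x_i,y,z,h$ and their images under $\sigma_L$;
\item the elements $\lambda_L$, $\mu_L$ and $\theta_L-\sigma_L(\theta_L)$.
\end{itemize}
Reducing modulo $\tau^k$, the inclusion and $\sigma_L$ give $\C$-algebra
homomorphisms $\gamma:R\to S$ and $\eta_L:R\to S$. We also regard
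$\lambda_L,\mu_L$ as elements of $S$.

Let $\Sigma$ be the set of all $(t,\eta,\lambda,\mu)$, where $t\in U^{n+2}$,
$\eta:R\to S$ is a $\C$-algebra homomorphism and $\lambda,\mu\in S$, such that
\begin{equation}\label{sigma}
\gamma(t)=\lambda\,\eta(t),\qquad\gamma(J(t))=\mu\,\eta(J(t)).
\end{equation}
As $J$ commutes with pull-back, $\Sigma$ contains the affine spaces
$$
\Sigma_L=(s_0^{-1}A_m(L))^{n+2}\times\{(\eta_L,\lambda_L,\mu_L)\}.
$$

\begin{proposition}\label{count}
The set $\Sigma$ has at most $\exp(c_n\vol(X))$ irreducible components.
\end{proposition}

\begin{proof}
A homomorphism $\eta$ is given by the images of $x_1,\dots,x_n,y,z$, subject to
the two relations of $R$. By Lemma \ref{degrees} we can apply Corollary
\ref{series} with
$$
w=(n+2)P_m(X),\quad q=n+4,\quad b=n+1,\quad E=3(n+1)\delta+1.
$$
By \eqref{minvol} and \eqref{pluri}, each of $w$, $k$, $E$ is at most
$c_n\vol(X)$.
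\end{proof}

\subsection{The geometric lemma for subfields}

The equations \eqref{sigma} only ask that two branches of $\varphi_t(X)$ be
tangent up to order $k$ along an arc. We show that on a component through
$\Sigma_L$ this prevents $\varphi_t$ from being birational.

\begin{lemma}\label{geom2}
Let $\Gamma$ be an irreducible component of $\Sigma$ containing $\Sigma_L$. If
$(t,\eta,\lambda,\mu)$ is a general point of $\Gamma$, then $L(t)\ne\K$.
\end{lemma}

\begin{proof}
Since $m\ge r$, the system $A_m(L)$ is birational on a model of $L$. So the last
entry $J_{n+1}(t)$ of $J(t)$ is non-zero at a general point of $\Sigma_L$. Let
$\Gamma^0\subset\Gamma$ be the open set where $J_{n+1}(t)\ne0$ and where $\eta(h)$
and $\gamma(\theta_L)-\eta(\theta_L)$ are units of $S$. It meets $\Sigma_L$. For
$p=(t,\eta,\lambda,\mu)\in\Gamma^0$, both $\gamma$ and $\eta$ extend to $R[1/h]$.
For $j\le j_0$ we define
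$$
V_j(p)=\{g\in W_j\,|\,\gamma(g)=(\lambda\mu)^j\eta(g)\}.
$$
Clearly $V_1(p)^j\subset V_j(p)$. Put $a=\dim A_m(L)$.

\smallskip
\emph{Step 1: for general $p$, $\dim V_j(p)\le\kappa j^na$.} If
$p\in\Sigma_L\cap\Gamma^0$, then $V_j(p)$ is defined by $T_{L,j}(g)\equiv0$ modulo
$\tau^k$. The arc is adapted to $T_{L,j}(W_j)$, which has dimension at most $k$. So
$V_j(p)=\ker T_{L,j}\cong A_{jl}(L)$. The claim follows from Lemma \ref{growth} and
the upper semicontinuity of the dimension of a kernel.

\smallskip
\emph{Step 2: for general $p$, $\dim V_1(p)\ge a$.} Let
$(\dot t,\dot\eta,\dot\lambda,\dot\mu)$ be tangent to $\Gamma$ at $p$. Here
$\dot\eta:R\to S$ is a derivation along $\eta$. Since $R$ is \'etale over $\C[x]$,
we have $\dot\eta(g)=\sum_i\dot\eta(x_i)\eta(\partial_ig)$. Differentiating the
first equation of \eqref{sigma} we obtain
$$
\gamma(\dot t)=\lambda\,\eta(\dot t)+\dot\lambda\,\eta(t)
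+\lambda\sum_i\dot\eta(x_i)\,\eta(\partial_it).
$$
Multiply on the left by the row $\gamma(J(t))=\mu\,\eta(J(t))$. By \eqref{kill},
$$
\gamma(J(t)\cdot\dot t)=\lambda\mu\,\eta(J(t)\cdot\dot t).
$$
Thus the $W_1$-valued $1$-form $\Omega=J(t)\cdot dt$ maps $T_p\Gamma$ into $V_1(p)$.

It remains to see that $\Omega$ has rank at least $a$ at a general point of
$\Gamma$. Its restriction to $\Sigma_L\cap\Gamma^0$ has rank at least $a$, because
moving only the last entry of $t$ gives the injective map
$\dot t_{n+1}\mapsto J_{n+1}(t)\dot t_{n+1}$. Let $\tilde\Gamma\to\Gamma$ be a
resolution, and let $\tilde\Sigma\subset\tilde\Gamma$ be an irreducible subvariety
dominating $\Sigma_L$. By generic smoothness of $\tilde\Sigma\to\Sigma_L$, the
pull-back of $\Omega$ to $\tilde\Gamma$ has rank at least $a$ at a general point of
$\tilde\Sigma$. On the smooth variety $\tilde\Gamma$ the rank is lower
semicontinuous, which proves the claim.

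\smallskip
\emph{Step 3.} Let $p\in\Gamma^0$ satisfy the conclusions of Steps 1 and 2, and
suppose that $L(t)=\K$. Put $V=V_1(p)$. By \eqref{inW} and \eqref{sigma}, $V$
contains $J_{n+1}(t)t_0,\dots,J_{n+1}(t)t_{n+1}$, so it defines a birational map.
Moreover $\dim V^j\le\kappa j^n\dim V$ for $j\le j_0$.

The function $\theta_L$ is a quotient of two sections of $mK_X$. Since
$P_{l-m}(X)>0$, it is also a quotient of two sections of $lK_X$. Lemma \ref{castel}
gives non-zero $A,B\in V_{j_0}(p)$ with $B=\theta_LA$. Then
$$
\gamma(\theta_L)\gamma(A)=\gamma(B)=(\lambda\mu)^{j_0}\eta(\theta_L)\eta(A)
=\eta(\theta_L)\gamma(A).
$$
As $\gamma(\theta_L)-\eta(\theta_L)$ is a unit, $\gamma(A)=0$. But the arc is
adapted to $W_{j_0}$, which has dimension $k$. Hence $A=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thsub}}

We first record the rigidity statement that we need.

\begin{lemma}\label{rigid}
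Let $b\mapsto t(b)$ be a morphism from a smooth irreducible curve $T$ to
$U^{n+2}\setminus\{0\}$. Assume that $L(t(b_0))$ is of general type and of finite
index for some $b_0\in T$. Then there is a subfield $L^*\subset\K$ such that
$L(t(b))\subset L^*$ for all $b$, with equality for infinitely many $b$.
\end{lemma}

\begin{proof}
Let $Y_b\subset\PP^{n+1}$ be the closure of the image of $\varphi_{t(b)}$, and let
$\mathcal Y\subset\PP^{n+1}\times T$ be the closure of the image of $X\times T$.
The fibre of $\mathcal Y$ over $b$ contains $Y_b$, and equals it for general $b$.
In particular $\dim\mathcal Y=n+1$.

Let $\mathcal Y'\to\mathcal Y$ be a projective resolution. The general fibre of
$\mathcal Y'\to T$ is irreducible and birational to $Y_b$, so all the fibres are
connected. Some component of the fibre over $b_0$ dominates $Y_{b_0}$. It has the
same dimension as $Y_{b_0}$, hence it is of general type. By Theorem \ref{known} d),
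$L(t(b))$ is of general type for all $b$ outside a countable set. By Theorem
\ref{known} c), it equals a fixed field $L^*$ for infinitely many $b$.

Finally, $L(t)\subset L^*$ is a closed condition on $t\ne0$. Indeed it says that
$t_i\otimes t_j=t_j\otimes t_i$ in $\K\otimes_{L^*}\K$ for all $i,j$. So it holds on
the whole of $T$.
\end{proof}

\begin{proposition}\label{maximal}
There are at most $\exp(c_n\vol(X))$ maximal subfields.
\end{proposition}

\begin{proof}
By Proposition \ref{count}, it suffices to prove that $L=L'$ whenever a component
$\Gamma$ of $\Sigma$ contains both $\Sigma_L$ and $\Sigma_{L'}$. Choose a point of
$\Sigma_L$ with $L(t)=L$, a point of $\Sigma_{L'}$ with $L(t)=L'$, and a point in
the dense open set given by Lemma \ref{geom2}. These three points lie on an
irreducible curve in $\Gamma\cap\{t\ne0\}$. Applying Lemma \ref{rigid} to its
normalization, we get a field $L^*$ containing $L$ and $L'$. By Lemma \ref{geom2},
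$L^*\ne\K$. Maximality gives $L=L^*=L'$.
\end{proof}

Let $s(X)$ be the number of subfields of $\K$ of general type and of finite index,
including $\K$. By Proposition \ref{maximal} and \eqref{minvol}, there is a constant
$c$, depending only on $n$, such that the number of maximal subfields is at most
$e^{c\vol(X)}-1$. We claim that $s(X)\le e^{2c\vol(X)}$.

A finite extension of a field of general type is of general type. So every proper
subfield counted by $s(X)$ lies in a maximal one, say $\C(Y)$, and
$\vol(Y)\le\vol(X)/2$. In view of \eqref{minvol} we may use induction on
$\lfloor\log_2(r^n\vol(X))\rfloor$. This gives $s(Y)\le e^{c\vol(X)}$, and hence
$$
s(X)\le1+(e^{c\vol(X)}-1)\,e^{c\vol(X)}\le e^{2c\vol(X)}.
$$
Theorem \ref{thsub} is proved. \qed

\section{Targets of any dimension}

Let $m^{(d)}(X)$ be the part of the sum $m(X)$ which comes from targets of dimension
$d$. If $X$ is of general type, it dominates at most $s(X)$ birational classes of
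$n$-dimensional varieties of general type. So Theorems \ref{thfixed} and
\ref{thsub} give
\begin{equation}\label{equi}
m^{(n)}(X)\le\exp(c_n\vol(X)).
\end{equation}
We reduce the other dimensions to this case by multiplying the targets by a power of
a curve.

\begin{proposition}\label{reduce}
Assume that $|D|$ defines a generically finite rational map on $X$, and that
$m^{(d)}(X)>0$. Then there is an $n$-dimensional variety $X'$ of general type such that
$$
m^{(d)}(X)\le m^{(n)}(X'),\qquad\vol(X')\le2^n\vol(K_X+3nD).
$$
\end{proposition}

\begin{proof}
If $d=n$, take $X'=X$. Otherwise put $j=n-d$. By Theorem \ref{known} c) there is a
curve $C$ of genus $2$ which is not dominated by $X$. Write it as $y^2=Q(x,1)$, where
$Q$ is a binary sextic.

Take general sections $a_1,b_1,\dots,a_j,b_j$ of $D$, and put $\phi_i=a_i/b_i$. The
quotients of sections of $D$ generate a field of transcendence degree $n$, and
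$m^{(d)}(X)$ is finite. So the $\phi_i$ are algebraically independent over
$f^*\C(Z)$ for every map $f:X\dashrightarrow Z$ counted by $m^{(d)}(X)$. Let $X'$ be
a smooth projective model of
$$
\K\left(\sqrt{Q(\phi_1,1)},\dots,\sqrt{Q(\phi_j,1)}\right).
$$
It has a natural map $g:X'\dashrightarrow C^j$, and $f\mapsto(f,g)$ is an injection
$$
M(X,Z)\hookrightarrow M(X',Z\times C^j).
$$
In particular $X'$ is of general type.

Suppose that $Z,Z'$ are dominated by $X$ and that there is a birational map
$Z\times C^j\dashrightarrow Z'\times C^j$. Since $Z$ does not dominate $C$, this map
sends a general fibre $Z\times\{p\}$ birationally onto a fibre $Z'\times\{p'\}$. So
different birational classes of targets remain different after multiplication by
$C^j$. This proves the first inequality.

Let $\pi:X^\nu\to X$ be the normalization of $X$ in $\C(X')$. It has degree at most
$2^j$. In codimension one it is ramified only over the divisors
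$\{Q(a_i,b_i)=0\}\in|6D|$, with index at most $2$. Hence
$\pi^*(K_X+3jD)-K_{X^\nu}$ is $\mathbb Q$-linearly equivalent to an effective
divisor. The pluricanonical forms of $X'$ are regular on the smooth locus of $X^\nu$,
so
$$
\vol(X')\le2^j\vol(K_X+3jD)\le2^n\vol(K_X+3nD).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
For b) we may assume $m(X)>0$. Then $\vol(K_X+3nD)\ge(2r)^{-n}$, by Proposition
\ref{reduce} and \eqref{minvol}. The same proposition and \eqref{equi} give
$$
m(X)=\sum_{d=1}^nm^{(d)}(X)\le n\exp(c_n\vol(K_X+3nD)),
$$
and the factor $n$ can be absorbed in the constant. Part a) is the case $D=rK_X$.
\end{proof}

\begin{remark}\label{lower}
Kani \cite{Ka} showed that the number of subfields of general type of the function
field of a curve is not polynomially bounded in the genus. His idea works in every
dimension. Let $C_0$ be a curve of genus $2$ with hyperelliptic coordinate $x$.
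Adjoining the square roots of $x-a_1,\dots,x-a_k$, with $a_i\in\C$ general, we get a
Galois cover $C\to C_0$ with group $(\mathbb Z/2)^k$ and with $2g(C)-2\le2^k(k+3)$.
This group has at least $2^{\lfloor k^2/4\rfloor}$ subgroups. So the varieties
$X=C\times C_0^{n-1}$ have unbounded volume and, for large $k$, satisfy
$$
m(X)\ge s(X)\ge\exp(c\log^2\vol(X))
$$
for some $c>0$. The largest value of $\log m(X)$ among $n$-dimensional varieties of
general type with volume at most $v$ therefore has order between $\log^2v$ and $v$.
We do not know its exact order.
\end{remark}

\begin{thebibliography}{ACGH}

\bibitem[AP]{AP} A. Alzati, G.P. Pirola, \emph{Some remarks on the de Franchis
theorem}, Ann. Univ. Ferrara Sez. VII \textbf{36} (1990), 45--52.

\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris,
\emph{Geometry of algebraic curves I}, Springer, 1985.

\bibitem[BD]{BD} T. Bandman, G. Dethloff, \emph{Estimates of the number of rational
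mappings from a fixed variety to varieties of general type}, Ann. Inst. Fourier
\textbf{47} (1997), 801--824.

\bibitem[BJR]{BJR} F. Bartsch, A. Javanpeykar, E. Rousseau, \emph{The theorem of
Maehara--Severi for maps of general type}, arXiv:2602.02314.

\bibitem[Bi]{Bi} G. Binyamini, \emph{Bezout-type theorems for differential fields},
Compos. Math. \textbf{153} (2017), 867--888.

\bibitem[Bo]{Bo} E. Bombieri, \emph{Canonical models of surfaces of general type},
Publ. Math. IH\'ES \textbf{42} (1973), 171--219.

\bibitem[Ca]{Ca} F. Campana, \emph{Orbifolds, special varieties and classification
theory}, Ann. Inst. Fourier \textbf{54} (2004), 499--630.

\bibitem[dF]{dF} M. de Franchis, \emph{Un teorema sulle involuzioni irrazionali},
Rend. Circ. Mat. Palermo \textbf{36} (1913), 368.

\bibitem[GP]{GP} L. Guerra, G.P. Pirola, \emph{On the finiteness theorem for rational
maps on a variety of general type}, Collect. Math. \textbf{60} (2009), 261--276.

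\bibitem[HM]{HM} C. Hacon, J. McKernan, \emph{Boundedness of pluricanonical maps of
varieties of general type}, Invent. Math. \textbf{166} (2006), 1--25.

\bibitem[He]{He} G. Heier, \emph{Effective finiteness theorems for maps between
canonically polarized compact complex manifolds}, Math. Nachr. \textbf{278} (2005),
133--140.

\bibitem[Ka]{Ka} E. Kani, \emph{Bounds on the number of non-rational subfields of a
function field}, Invent. Math. \textbf{85} (1986), 185--198.

\bibitem[KO]{KO} S. Kobayashi, T. Ochiai, \emph{Meromorphic mappings onto compact
complex spaces of general type}, Invent. Math. \textbf{31} (1975), 7--16.

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II},
Springer, 2004.

\bibitem[LM]{LM} R. Lazarsfeld, M. Musta\c t\u a, \emph{Convex bodies associated to
linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.

\bibitem[Ma]{Ma} K. Maehara, \emph{A finiteness property of varieties of general
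type}, Math. Ann. \textbf{262} (1983), 101--123.

\bibitem[NP]{NP} J.C. Naranjo, G.P. Pirola, \emph{Bounds of the number of rational
maps between varieties of general type}, Amer. J. Math. \textbf{129} (2007),
1689--1709.

\bibitem[Os]{Os} C.F. Osgood, \emph{An effective lower bound on the ``diophantine
approximation'' of algebraic functions by rational functions}, Mathematika
\textbf{20} (1973), 4--15.

\bibitem[Tk1]{Tk1} S. Takayama, \emph{Pluricanonical systems on algebraic varieties of
general type}, Invent. Math. \textbf{165} (2006), 551--587.

\bibitem[Tk2]{Tk2} S. Takayama, \emph{On the invariance and the lower semi-continuity
of plurigenera of algebraic varieties}, J. Algebraic Geom. \textbf{16} (2007), 1--18.

\bibitem[Ta1]{Ta1} M. Tanabe, \emph{A bound for the theorem of de Franchis}, Proc.
Amer. Math. Soc. \textbf{127} (1999), 2289--2295.

\bibitem[Ta2]{Ta2} M. Tanabe, \emph{Improved bounds on the number of holomorphic maps
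between compact Riemann surfaces}, arXiv:2605.21137.

\bibitem[Ts]{Ts} H. Tsuji, \emph{Pluricanonical systems of projective varieties of
general type I, II}, Osaka J. Math. \textbf{43} (2006), 967--995, and \textbf{44}
(2007), 723--764.

\end{thebibliography}

\end{document}
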